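\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newtheorem{defi}{\indent Definition}
\newtheorem{lemma}[defi]{\indent Lemma}
\newtheorem{cor}[defi]{\indent Corollary}
\newtheorem{theo}[defi]{\indent Theorem}
\newtheorem{prop}[defi]{\indent Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\G}{\mathcal{G}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\SP}{\#\mathsf{P}}
\newcommand{\GapP}{\mathsf{GapP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\begin{document}

\title{A universality theorem for Specht modules of diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pictures describe the decomposition of the Specht module of a skew Young diagram. This module is defined for any finite set of cells, and it is an old problem to find a Littlewood--Richardson rule in that generality. We show that the rank of the coefficient matrix of any symbolic determinant in two sets of variables is a multiplicity in the Specht module of a diagram of polynomial size. It follows that no such rule exists unless the polynomial hierarchy collapses, that computing the multiplicities or the dimension is $\PSPACE$-complete, and that the dimension depends on the characteristic even when the group algebra is semisimple.
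\end{abstract}

\maketitle

\section*{Introduction}

Pictures go back to the work of James and Peel on Specht modules of skew Young diagrams \cite{JP}. Zelevinsky proved that they count the intertwiners between two such modules, a symmetric form of the Littlewood--Richardson rule \cite{Z}. Malvenuto and Reutenauer carried the notion over to double posets \cite{MR}. Foissy, Malvenuto and Patras extended it to double quasi-posets, in the hope of new approaches to classical questions on tableaux and Young subgroups \cite{FMP}.

One such question is as old as pictures themselves. James and Peel attach a representation $S^D$ of the symmetric group to \emph{every} diagram, that is, to every finite set $D$ of cells. A diagram is a double quasi-poset, its cells being compared by rows and by columns, and $S^D$ reflects the relative position of the two corresponding Young subgroups. One would like a combinatorial rule for the multiplicity $m_\lambda(D)$ of the irreducible module $S^\lambda$ in $S^D$, or at least a set of tableaux counted by $\dim S^D$.

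Much is known for special families. There are rules for the diagrams of permutations \cite{KP}, for column-convex, northwest and percentage-avoiding diagrams \cite{RS1,RS2}, and for forests \cite{Liu1}. Geometry provides character formulas for northwest diagrams and diagrams with three rows \cite{Mag,vdKM}. For arbitrary diagrams, Liu conjectured a description by cohomology classes in Grassmannians \cite{Liu2}, which Pawlowski disproved \cite{Paw}. To our knowledge, the existence of a general rule has remained open, as has the question whether $\dim S^D$ depends on the ground field.

We address both questions through a universality theorem. Let $P(x,y)$ be the determinant of a matrix whose entries are $0$, $\pm1$, $\pm x_t$ or $\pm y_t$, and let $\rk P$ be the least number of products $a(x)b(y)$ with sum $P$. We construct in polynomial time a diagram $D$ and a partition $\lambda$ such that
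$$m_\lambda(D)=\rk P$$
(Theorem \ref{univ}). Taking for $P$ a large prime $p$ gives a diagram with fewer than $p$ cells whose Specht module has smaller dimension over $\F_p$ than over $\Q$ (Theorem \ref{char}). A second choice shows that, unless the polynomial hierarchy collapses, $m_\lambda(D)$ does not count pictures, patterns, tableaux, or any other efficiently recognizable objects (Theorem \ref{norule}). A third shows that every function computable in polynomial space is a multiplicity, up to an explicit additive term (Theorem \ref{pspace}). Computing $\dim S^D$ is $\PSPACE$-complete as well (Theorem \ref{dim}).

For comparison, counting pictures between skew diagrams is $\SP$-complete, by a recent result of Panova \cite{Pan}. Kronecker, plethysm and Schubert coefficients are differences of two counting functions, see \cite{Pak}. For $m_\lambda(D)$, even such a signed formula would force $\mathsf{PP}=\PSPACE$. The use of complexity theory to exclude combinatorial interpretations follows \cite{IPP,Pak}. Some hypothesis of this kind is unavoidable, since a rule exists trivially if $\mathsf P=\PSPACE$.

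In Section \ref{s1} we express multiplicities as ranks of determinants. Section \ref{s2} relates these determinants, for thick hooks, to sparse linear systems. Section \ref{s3} sets up some constructions of projective geometry, which Section \ref{s4} turns into diagrams to prove the main theorem. The last four sections draw the consequences, for the ground field (Section \ref{s5}), for rules (Section \ref{s6}), for signed formulas (Section \ref{s7}) and for dimensions (Section \ref{s8}).

\vspace{0.5cm}
\textbf{Notations.}
We put $[n]=\{1,\dots,n\}$. A partition $\lambda$ is identified with its set of cells $\{(a,b)\mid 1\leq b\leq\lambda_a\}$, and $f^\lambda$ is the number of its standard tableaux. The ground field is denoted by $K$; when it is omitted from the notation, $K=\Q$. On $K^k$ we use the standard basis $e_1,\dots,e_k$, the product $u\cdot v=\sum u_av_a$ and the determinant $[v_1,\dots,v_k]$.

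Algorithms receive diagrams and partitions as lists of cells. The polynomial hierarchy is denoted by $\PH$, and $\GapP$ is the class of differences of two $\SP$ functions.

\section{Diagrams and Specht modules}\label{s1}

\begin{defi}
A diagram is a finite set $D$ of pairs $(i,j)$ of positive integers; the cell $(i,j)$ lies in row $i$ and column $j$. Number the cells from $1$ to $n$, and let $R_D,C_D\subseteq\Sn$ be the subgroups preserving each row and each column, respectively. We put
$$r_D=\sum_{\pi\in R_D}\pi,\qquad c_D=\sum_{\pi\in C_D}\sgn(\pi)\pi,\qquad S^D_K=K[\Sn]\,c_Dr_D.$$
The left module $S^D_K$ is the Specht module of $D$.
\end{defi}

Up to isomorphism, it does not depend on the numbering. Suppose that $n!\neq0$ in $K$. We recall the following classical facts \cite{J}. The $S^\lambda_K$, for $\lambda$ a partition of $n$, are the simple modules. They have dimension $f^\lambda$, a divisor of $n!$, and $K[\Sn]=\prod_\lambda End(S^\lambda_K)$. The element $r_\lambda c_\lambda$ acts with rank one on $S^\lambda_K$ and as zero on the other simple modules.

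We write $m^K_\lambda(D)$ for the multiplicity of $S^\lambda_K$ in $S^D_K$. It equals the rank of $c_Dr_D$ acting on $S^\lambda_K$.

\begin{defi}
Let $P(x,y)$ be an integer polynomial in two sets of variables. Arrange its coefficients in a matrix, with rows indexed by the monomials in $x$ and columns by the monomials in $y$. The rank of this matrix over $K$ is denoted by $\rk_KP$.
\end{defi}

This number is invariant under extensions of $K$.

\begin{lemma}\label{rank}
Let $K$ be infinite and let $F(g,h)$, $P(x,y)$ be two polynomials. Let $\G$ and $\h$ be Zariski dense sets of values for $g$ and $h$. Assume that on $\G\times\h$
$$F(g,h)=\alpha(g)\,\beta(h)\,P(x(g),y(h)),$$
where $\alpha,\beta$ vanish nowhere and the maps $g\mapsto x(g)$, $h\mapsto y(h)$ have dense images. Then $\rk_KF=\rk_KP$.
\end{lemma}

\begin{proof}
Monomials are linearly independent functions on a dense set. Hence the rank of a polynomial is the rank of the infinite matrix of its values on any product of two dense sets. The matrix of values of $F$ is obtained from that of $P$ by repeating and rescaling rows and columns.
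\end{proof}

\begin{defi}
Let $D$ and $\lambda$ have $n$ cells, and let $g=(g_{ia})$, $h=(h_{jb})$ be matrices of variables. We put, up to sign,
$$F_{D,\lambda}(g,h)=\det\big(g_{ia}h_{jb}\big)_{(i,j)\in D,\ (a,b)\in\lambda}.$$
\end{defi}

The next statement is a form of skew Howe duality \cite{H}. We give a direct proof.

\begin{prop}\label{howe}
If $n!\neq0$ in $K$, then $m^K_\lambda(D)=\rk_KF_{D,\lambda}$.
\end{prop}

\begin{proof}
Expand the determinant as a sum over the bijections $\pi:D\to\lambda$, viewed as elements of $\Sn$. The monomial in $g$ attached to $\pi$ records how many cells of each row of $D$ are sent to each row of $\lambda$. These numbers classify the double cosets $O=R_\lambda\pi R_D$. In the same way, the monomials in $h$ correspond to the double cosets $O'=C_\lambda\pi C_D$.

Let $A=K[\Sn]$ and let $\varepsilon:A\to K$ be the coefficient of the identity. The entry $(O,O')$ of the coefficient matrix is
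$$\sum_{\pi\in O\cap O'}\sgn(\pi)=\varepsilon\Big(\sum_{\pi\in O'}\sgn(\pi)\pi\cdot\sum_{\pi\in O}\pi^{-1}\Big).$$
The two factors on the right run over bases of $c_\lambda Ac_D$ and of $r_DAr_\lambda$. So $\rk_KF_{D,\lambda}$ is the rank of the bilinear form
$$(a,b)\longmapsto\varepsilon(c_\lambda\,a\,c_Dr_D\,b\,r_\lambda)=\varepsilon(r_\lambda c_\lambda\,a\,c_Dr_D\,b)$$
on $A\times A$. Now $\varepsilon=\sum_\mu\frac{f^\mu}{n!}\operatorname{tr}_{S^\mu_K}$. By the properties of $r_\lambda c_\lambda$, the form equals $\phi(a\,c_Dr_D\,b\,v)$ for some nonzero $v\in S^\lambda_K$ and $\phi\in(S^\lambda_K)^*$. As $a$ and $b$ vary, $bv$ runs over $S^\lambda_K$ and $\phi\circ a$ over its dual. The rank of the form is therefore the rank of $c_Dr_D$ on $S^\lambda_K$.
\end{proof}

\textbf{Example.} Let $D=\{(1,1),(2,2),(3,3)\}$ and $\lambda=(2,1)$. With $x_i=g_{i2}/g_{i1}$ and $y_i=h_{i2}/h_{i1}$,
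$$F_{D,\lambda}=\pm\prod_ig_{i1}h_{i1}\cdot\big((x_2-x_1)(y_3-y_1)-(x_3-x_1)(y_2-y_1)\big).$$
The rank is $2$, which is the multiplicity of $S^{(2,1)}$ in the regular representation.\\

\textbf{Remark.} If $D\subseteq[I]\times[J]$ and $m_\lambda(D)\neq0$, then $\lambda\subseteq[I]\times[J]$. Indeed, the columns $(1,b)$ of the matrix defining $F_{D,\lambda}$ span a space of dimension at most $J$, and the columns $(a,1)$ one of dimension at most $I$.

\section{Thick hooks and linear systems}\label{s2}

By a system we mean a finite list of linear forms in finitely many unknowns. If there are as many forms as unknowns, it has a determinant, defined up to sign. We use three rules of elimination.

\begin{lemma}\label{elim}
Consider a square system and $r$ of its unknowns $z_1,\dots,z_r$.
\begin{enumerate}
\item Suppose that it contains forms $z_s-\ell_s$, $s\in[r]$, with no $\ell_s$ involving $z_1,\dots,z_r$. Deleting these forms and substituting $\ell_s$ for $z_s$ preserves the determinant.
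\item Suppose that $z_1,\dots,z_r$ occur in only $r$ forms, with coefficient vectors $v_1,\dots,v_r\in K^r$. The determinant is $[v_1,\dots,v_r]$ times that of the other forms.
\item Suppose that $z_1,\dots,z_r$ occur in only $r+1$ forms $L_1,\dots,L_{r+1}$, with coefficient vectors $v_1,\dots,v_{r+1}$. Put $\gamma_s=(-1)^s[v_1,\dots,\widehat{v_s},\dots,v_{r+1}]$. Then $\sum\gamma_sv_s=0$. Deleting the $r$ unknowns and replacing the $r+1$ forms by $\sum\gamma_sL_s$ preserves the determinant.
\end{enumerate}
\end{lemma}

\begin{proof}
The relation $\sum\gamma_sv_s=0$ is Cramer's rule. Points (2) and (3) are the Laplace expansion along the columns of $z_1,\dots,z_r$. Point (1) reduces to (2) by row operations.
\end{proof}

Fix integers $I\geq k\geq2$ and $J\geq2$. The associated \emph{thick hook} is the partition
$$\Gamma=(J^k,2^{I-k})=\{(a,b)\in[I]\times[J]\mid a\leq k\text{ or }b\leq2\}.$$
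It has $k(J-2)+2I$ cells.\\

\textbf{Notations.} Let $K$ be infinite. For $g\in GL_I(K)$, let $u_i\in K^k$ consist of the first $k$ entries of row $i$. For $h\in GL_J(K)$, let $w_j\in K^2$ consist of the first two entries of row $j$. Let $\G$ be the set of $g$ such that any $k$ of the $u_i$ are independent, and $\h$ the set of $h$ such that any two of the $w_j$ are independent. Both sets are dense. For two functions on $\G\times\h$, we write $F\approx F'$ if $F=\alpha(g)\beta(h)F'$ with $\alpha,\beta$ nowhere zero.

\begin{lemma}\label{hook}
Let $D\subseteq[I]\times[J]$ have as many cells as $\Gamma$. Take unknown vectors $\eta_1,\dots,\eta_I\in K^2$ and $\xi_3,\dots,\xi_J\in K^k$, put $\xi_1=\xi_2=0$, and let $\Sigma_D$ be the system
$$L_{ij}=u_i\cdot\xi_j+\eta_i\cdot w_j,\qquad(i,j)\in D.$$
Then $F_{D,\Gamma}\approx\det\Sigma_D$.
\end{lemma}

\begin{proof}
Let $g_a$ and $h_b$ be the columns of $g$ and $h$. The tensors $g_a\otimes h_b$, $(a,b)\in\Gamma$, are a basis of a subspace $T$ of $K^I\otimes K^J$. In this basis, $F_{D,\Gamma}$ is the determinant of the coordinate projection $T\to K^D$.

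Since $[w_1,w_2]\neq0$, the vectors $h_1,h_2,e_3,\dots,e_J$ are a basis of $K^J$. So $T$ has a second basis, made of the $e_i\otimes h_b$ with $b\leq2$ and the $g_a\otimes e_j$ with $a\leq k$, $j\geq3$. In the second basis the projection is $\Sigma_D$. The change of basis is block triangular, with determinant $\pm(\det g)^2(\det h/[w_1,w_2])^k$.
\end{proof}

\textbf{Remark.} Viewing $D$ as a bipartite graph, $\Sigma_D$ is the bipartite rigidity matrix of Kalai, Nevo and Novik \cite{KNN}, with two vertices pinned.

\section{Terms}\label{s3}

We now build vectors by repeatedly intersecting a line with a hyperplane. The idea of encoding algebra by incidences is von Staudt's. It underlies Mn\"ev's universality theorem \cite{Mn} and, closer to the form needed here, the work of Sturmfels and Whiteley \cite{SW}. We fix $k\geq5$.

\begin{defi}
The atoms are symbols $\mathsf e_1,\dots,\mathsf e_k$, $\mathsf f$, and one symbol $\mathsf x_t$ for each variable $x_t$. A term is either an atom or a compound term
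$$\tau=\langle\tau_1,\tau_2\mid\tau_3,\dots,\tau_{k+1}\rangle,$$
where the $\tau_s$ are terms and no atom is listed twice on the same side of the bar. Once the atoms are given values in $K^k$, every term has a value: if $\tau_s$ has value $v_s$, then $\tau$ has value
$$[v_1,v_3,\dots,v_{k+1}]\,v_2-[v_2,v_3,\dots,v_{k+1}]\,v_1.$$
The values of the atoms are standard if they are $e_a$ for $\mathsf e_a$, $(1,\dots,1)$ for $\mathsf f$, and a vector $(1,-x_t,*,\dots,*)$ for $\mathsf x_t$.
\end{defi}

\begin{lemma}\label{staudt}
Let $v$ be a vector with coordinates among $0,\pm1,\pm x_t$, at least one of them being $\pm1$. One can construct in polynomial time a compound term, involving $O(k)$ brackets, whose value is $\pm v$ for all standard values of the atoms.
\end{lemma}

\begin{proof}
The bracket is multilinear, so we may ignore global signs and write values in place of terms. Let $a,b,c$ be distinct. Then:
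\begin{align}
\langle e_a,e_b\mid u,\ (e_i)_{i\neq a,b}\rangle&=\pm(u_ae_a+u_be_b),\label{t1}\\
\langle e_a,e_c\mid e_a-\alpha e_b,\ e_b-\beta e_c,\ (e_i)_{i\neq a,b,c}\rangle&=\pm(e_a-\alpha\beta e_c),\label{t2}\\
\langle u,e_c\mid e_a+\beta e_c,\ (e_i)_{i\neq a,c}\rangle&=\pm(u+\beta e_c),\label{t3}
\end{align}
where (\ref{t3}) assumes $u_a=1$ and $u_c=0$. Indeed, in these three cases the linear form $z\mapsto[z,v_3,\dots,v_{k+1}]$ is, up to sign, $u_bz_a-u_az_b$, then $\alpha\beta z_a+\beta z_b+z_c$, then $\beta z_a-z_c$.

We first obtain $e_a-\gamma e_b$, for all $a\neq b$ and $\gamma\in\{\pm1,\pm x_t\}$, with a bounded number of brackets. Formula (\ref{t1}) applied to $\mathsf f$ gives $\gamma=-1$, and then (\ref{t2}) gives $\gamma=1$. Formula (\ref{t1}) applied to $\mathsf x_t$ gives $e_1-x_te_2$. Choose $c\notin\{1,2,a,b\}$. By (\ref{t2}) we get successively $e_1-x_te_c$, $e_a-x_te_c$ and $e_a\mp x_te_b$, the middle step being omitted if $a=1$.

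We may assume $v_a=1$. Start from $e_a$ and apply (\ref{t3}) once for each $c\neq a$, with $\beta=v_c$. The result is $\pm v$.
\end{proof}

\section{Universality}\label{s4}

\begin{defi}
A symbolic matrix is a square matrix with entries among $0,\pm1,\pm x_t,\pm y_t$. A formula is an expression built from $\pm1$ and the variables $x_t,y_t$ by additions and multiplications.
\end{defi}

Up to sign, a formula of length $s$ is the determinant of a symbolic matrix of size $O(s)$, which can be found in polynomial time \cite{V1}. To see this, represent each leaf by a directed path with two edges, weighted by the leaf and by $1$. Compose in parallel for sums and in series for products. If $W$ is the weighted adjacency matrix, the formula is an entry of $(Id-W)^{-1}$, hence a cofactor of the unipotent matrix $Id-W$.

\begin{theo}\label{univ}
There is a polynomial time algorithm which associates with a symbolic matrix $M$ a diagram $D\subseteq[I]\times[J]$ and a thick hook $\Gamma=(J^k,2^{I-k})$, with the same number $n$ of cells, such that
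$$\rk_KF_{D,\Gamma}=\rk_K\det M$$
for every field $K$. In particular, $m^K_\Gamma(D)=\rk_K\det M$ whenever $n!\neq0$ in $K$.
\end{theo}

\begin{proof}
The construction does not involve $K$. To verify it, we may assume $K$ infinite.

\textit{First step: a normal form.} View $M$ as a system in unknowns $z_1,z_2,\dots$. If it has a zero row, replace it by the $2\times2$ matrix of ones. For each nonconstant entry $M_{ab}$, add an unknown $z'$ and the form $z'-M_{ab}z_b$, and replace the summand $M_{ab}z_b$ of the $a$-th form by $z'$. Finally, add an identity block if necessary, so that the size $d$ is at least $3$. The determinant has not changed. Each row now contains an entry $\pm1$ and at most one nonconstant entry. We discard the variables that do not occur in $M$.

Let $k=2d$ and $\Theta=\{0,\infty,1,y_1,y_2,\dots\}$. Put $\omega_\infty=(0,1)$, and $\omega_\theta=(1,\theta)$ for the other $\theta\in\Theta$. We list $4d=2k$ pairs $(v_s,\theta_s)$, each made of a vector of length $k$ and an element of $\Theta$:
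\begin{itemize}
\item for each $a\in[d]$, the pairs $(e_{d+a},0)$, $(e_a,\infty)$ and $(e_a-e_{d+a},1)$;
\item for each row of $M$, written $\phi+\theta\phi'$ with $\phi,\phi'$ free of $y$, the pair $((\phi,\phi'),\theta)$. Here $\theta$ is the variable $y_t$ occurring in the row; if there is none, $\theta=0$ and $\phi'=0$.
\end{itemize}
We claim that
\begin{equation}\label{normal}
\det\big(v_s\otimes\omega_{\theta_s}\big)_{s\in[2k]}=\pm\det M.
\end{equation}
The left side is the determinant of the forms $v_s\cdot(\xi+\theta_s\xi')$ in $\xi,\xi'\in K^k$, read as $v_s\cdot\xi'$ if $\theta_s=\infty$. By Lemma \ref{elim}(1), the first $3d$ forms can be eliminated by substituting $\xi=(z,0)$ and $\xi'=(0,z)$, with $z\in K^d$. The others become $(\phi+\theta\phi')\cdot z$, which proves (\ref{normal}).

By Lemma \ref{staudt}, each $v_s$ is, up to sign, the standard value of a compound term $\sigma_s$.\\

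\textit{Second step: the diagram.} To create a \emph{bundle} on a set of columns means to add $k$ new rows, each having its cells in exactly these columns. We begin with:
\begin{itemize}
\item the columns $1$ and $2$, and one further column $j_\theta$ for each $\theta\in\Theta$;
\item one row for each atom, with cells in the columns $1$ and $2$;
\item a bundle on the columns $j_\theta$, called the main bundle.
\end{itemize}
We define recursively how to \emph{attach} a term to a column $j$.
\begin{itemize}
\item For an atom, add the cell of column $j$ in the row of this atom.
\item For $\langle\tau_1,\tau_2\mid\tau_3,\dots,\tau_{k+1}\rangle$, create two new columns $j',j''$ and a bundle on $\{j',j'',j\}$. Attach $\tau_1,\tau_2$ to $j'$, and $\tau_3,\dots,\tau_{k+1}$ to $j''$.
\end{itemize}
The diagram $D$ is obtained by attaching $\sigma_s$ to $j_{\theta_s}$ for every $s\in[2k]$. No cell is added twice, by the definition of terms and because the $\sigma_s$ are compound.

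Let $A$ be the number of atoms and $B$ the total number of brackets in the $\sigma_s$. There are $2k+(k+1)B$ occurrences of terms, so $2k+kB$ occurrences of atoms. Hence
$$I=A+k+kB,\qquad J=2+|\Theta|+2B,$$
$$n=2A+k|\Theta|+3kB+(2k+kB)=k(J-2)+2I.$$
So $D$ has as many cells as $\Gamma$. As $B=O(k^2)$, we have $n=O(k^3)$.\\

\textit{Third step: elimination.} By Lemma \ref{hook}, $F_{D,\Gamma}\approx\det\Sigma_D$. Each operation below preserves the determinant up to $\approx$.

In every row $i$ we single out two columns $j',j''$. They are $1,2$ for the row of an atom, $j_0,j_\infty$ for the main bundle, and the two new columns for the bundle of a compound term. For any other cell $(i,j)$, write $w_j=\alpha w_{j'}+\beta w_{j''}$. The coefficients $\alpha,\beta$ are nowhere vanishing functions on $\h$. Replace $L_{ij}$ by
$$L_{ij}-\alpha L_{ij'}-\beta L_{ij''}=u_i\cdot(\xi_j-\alpha\xi_{j'}-\beta\xi_{j''}).$$
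Now $\eta_i$ occurs only in $L_{ij'}$ and $L_{ij''}$. Lemma \ref{elim}(2) removes $\eta_i$ and these two forms, at the cost of a factor $[w_{j'},w_{j''}]$.

In the row of an atom, the remaining forms are the $u_i\cdot\xi_j$. In a bundle, the $k$ vectors $u_i$ are a basis, and $\alpha,\beta$ do not depend on the row. At the cost of a function of $g$, we may therefore replace the $k$ forms of the bundle in column $j$ by the $k$ coordinates of
\begin{equation}\label{bundle}
\xi_j-\alpha\xi_{j'}-\beta\xi_{j''}.
\end{equation}

Give each atom the value $u_i$, where $i$ is its row. We claim that \emph{the forms and unknowns created by attaching a term of value $v$ to a column $j$ can be replaced by the single form $v\cdot\xi_j$}. For an atom this has just been shown. Consider a compound term whose arguments have values $p_1,\dots,p_{k+1}$. By induction, we may suppose that $\xi_{j'}$ and $\xi_{j''}$ occur only in (\ref{bundle}) and in the forms
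$$p_1\cdot\xi_{j'},\qquad p_2\cdot\xi_{j'},\qquad p_s\cdot\xi_{j''}\quad(s\geq3).$$
Rescaling $\xi_{j'}$, $\xi_{j''}$ and these $k+1$ forms by functions of $h$, we arrange that $\alpha=\beta=1$. Substitute $\xi_{j''}=\xi_j-\xi_{j'}$ by Lemma \ref{elim}(1). Up to signs, the forms containing $\xi_{j'}$ are then
$$p_1\cdot\xi_{j'},\qquad p_2\cdot\xi_{j'},\qquad p_s\cdot(\xi_{j'}-\xi_j)\quad(s\geq3).$$
Lemma \ref{elim}(3) replaces them by
$$-\sum_{s\geq3}\gamma_s\,p_s\cdot\xi_j=(\gamma_1p_1+\gamma_2p_2)\cdot\xi_j.$$
Here $\gamma_1=-[p_2,p_3,\dots,p_{k+1}]$ and $\gamma_2=[p_1,p_3,\dots,p_{k+1}]$, so $\gamma_1p_1+\gamma_2p_2=v$. The claim follows.

Let $v_s(g)$ be the value of $\sigma_s$. We are left with the forms $v_s(g)\cdot\xi_{j_{\theta_s}}$ and the forms (\ref{bundle}) of the main bundle. Use the latter to eliminate all the $\xi_{j_\theta}$ except $\xi_{j_0}$ and $\xi_{j_\infty}$. If $\omega_\theta(h)=(\alpha_\theta,\beta_\theta)$ denotes the coordinates of $w_{j_\theta}$ in the basis $(w_{j_0},w_{j_\infty})$, we obtain
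\begin{equation}\label{reduced}
F_{D,\Gamma}\approx\det\big(v_s(g)\otimes\omega_{\theta_s}(h)\big)_{s\in[2k]}.
\end{equation}

\textit{Fourth step: coordinates.} For $g\in\G$, the values of the atoms are in general position. They can thus be made standard by applying some $T\in GL_k(K)$ and rescaling each of them, the choices depending on $g$ only. This defines scalars $x_t(g)$. Rescaling an atom multiplies the value of a term by a power of the scaling factor. Applying $T$ changes a value $v$ into $Tv$ times a power of $\det T$. Consequently, $v_s(g)$ can be replaced in (\ref{reduced}) by the vector $v_s$ of the first step, evaluated at $x(g)$.

Similarly, apply the diagonal matrix with entries $1/\alpha_1,1/\beta_1$ to the vectors $\omega_\theta(h)$, and rescale them. They become the vectors $\omega_\theta$ of the first step, evaluated at
$$y_t(h)=\frac{\alpha_1\beta_{y_t}}{\beta_1\alpha_{y_t}}.$$
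By (\ref{normal}),
$$F_{D,\Gamma}(g,h)\approx(\det M)(x(g),y(h)).$$
A generic value of $x$ is attained by giving the atoms standard values and choosing the other entries of $g$ generically. A generic value of $y$ is attained by taking $w_{j_\theta}=\omega_\theta$. So both maps have dense images. Lemma \ref{rank} gives the equality of ranks, and Proposition \ref{howe} the last assertion.
\end{proof}

\begin{cor}\label{pit}
Deciding whether $S^\lambda$ occurs in $S^D$ is equivalent, under polynomial time many-one reductions, to deciding whether a symbolic matrix has nonzero determinant.
\end{cor}

\begin{proof}
One reduction is Theorem \ref{univ}. For the other, $m_\lambda(D)\neq0$ if and only if $F_{D,\lambda}\neq0$. Each entry $g_{ia}h_{jb}$ can be split into two entries by adding an unknown, as in the first step above.
\end{proof}

\section{The ground field}\label{s5}

\begin{theo}\label{char}
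For every sufficiently large prime $p$, there is a diagram $D$ with $n=O((\log p)^3)$ cells such that $n<p$ and
$$\dim S^D_{\F_p}<\dim S^D_{\Q}.$$
\end{theo}

\begin{proof}
Horner's scheme in base $2$ writes the constant $p$ as a formula of length $O(\log p)$. Theorem \ref{univ} yields $D$ and $\Gamma$ with $n=O((\log p)^3)$. For $p$ large we have $n<p$, so that
$$m^\Q_\Gamma(D)=1,\qquad m^{\F_p}_\Gamma(D)=0.$$
The rank of an integer matrix cannot increase modulo $p$. By Proposition \ref{howe}, $m^{\F_p}_\lambda(D)\leq m^\Q_\lambda(D)$ for all $\lambda$. Over both fields $\dim S^D_K=\sum_\lambda m^K_\lambda(D)f^\lambda$, whence the strict inequality.
\end{proof}

Thus, unconditionally, no set of tableaux indexes a basis of $S^D_K$ for all fields $K$, as standard tableaux do for skew diagrams.\\

\textbf{Remarks.}
\begin{enumerate}
\item The proof uses semisimplicity. It does not decide whether the dimension can drop at a given small prime.
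\item The equality of ranks in Theorem \ref{univ} holds in all characteristics. So for \emph{every} prime $p$, some rigidity matrix $\Sigma_D$ is generically invertible in characteristic $0$ and singular in characteristic $p$. The dependence of these matrices on the characteristic is studied in \cite{BDGGL}, in connection with tensor codes.
\end{enumerate}

\section{Rules and pictures}\label{s6}

From now on $K=\Q$. Empty rows and columns play no role, so we assume that a diagram with $n$ cells lies in $[n]\times[n]$.

\begin{defi}
A rule is a pair formed by a language $\mathcal R\in\PH$ and a polynomial $q$ such that, for all $D$ and $\lambda$ with $n$ cells,
$$m_\lambda(D)=\sharp\{z\in\{0,1\}^{q(n)}\mid(D,\lambda,z)\in\mathcal R\}.$$
\end{defi}

When $\mathcal R\in\mathsf P$, this says that the multiplicity is in $\SP$, the usual meaning of a combinatorial interpretation \cite{Pak}.\\

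\textbf{Example.} Suppose that $m_\lambda(D)$ were the number of pictures between two double quasi-posets computed from $(D,\lambda)$ in polynomial time. This would be a rule with $\mathcal R\in\mathsf P$, and likewise for the prepictures and semi-standard pictures of \cite{FMP}. Patterns, which are orbits of semi-standard pictures under automorphisms, would give a rule with $\mathcal R\in\mathsf{coNP}$: count the lexicographically least element of each orbit.\\

To exclude rules, we show that even a rough estimate of $m_\lambda(D)$ detects the exact value of a permanent. We go through the number of monomials of a formula, whose exact computation was studied in \cite{FMM}.

\begin{prop}\label{gap}
Given a square $0/1$ matrix $A$ and an integer $c$ in binary, one can construct in polynomial time $D$, $\lambda$ and an integer $N>0$ such that
\begin{align*}
\per A=c&\Longrightarrow m_\lambda(D)\leq N/10,&\per A\neq c&\Longrightarrow m_\lambda(D)\geq9N/10.
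\end{align*}
\end{prop}

\begin{proof}
Let $d$ be the size of $A$, and put $L=30d^2$, $N=(2L)^d$. The polynomial
$$G(z)=\prod_{j=1}^d\Big(\sum_{i=1}^dA_{ij}z_i\Big)-c\,z_1\cdots z_d=\sum_\nu G_\nu z^\nu$$
is homogeneous of degree $d$, and $G_{(1,\dots,1)}=\per A-c$. We set
$$E(x)=G(1-x_1,\dots,1-x_d)\prod_{i=1}^d(1+x_i+\dots+x_i^{L-1})^2.$$
The polynomial $P=E(x_1y_1,\dots,x_dy_d)$ has a formula of polynomial length. Its coefficient matrix is diagonal, so $\rk P$ is the number of monomials of $E$. By Theorem \ref{univ}, it suffices to estimate this number.

We have
$$E=\sum_\nu G_\nu\prod_{i=1}^d\psi_{\nu_i}(x_i),\qquad\psi_r(x)=(1-x)^{r-2}(1-x^L)^2.$$
For $0\leq r\leq d$, $\psi_r$ is a polynomial of degree less than $2L+d$. The polynomial $\psi_1=(1-x^L)(1+\dots+x^{L-1})$ has exactly $2L$ monomials. So the summand $\nu=(1,\dots,1)$ is zero if $\per A=c$, and has $N$ monomials otherwise.

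Any other $\nu$ has a coordinate $\nu_i\geq2$. In the corresponding summand, all exponents of $x_i$ lie in the set $\{0,L,2L\}+\{0,\dots,d-2\}$, which does not depend on $\nu$. All these summands together therefore involve at most
$$d\cdot3d\cdot(2L+d)^{d-1}\leq6d^2(2L)^{d-1}=N/10$$
distinct monomials. Both implications follow.
\end{proof}

\begin{theo}\label{norule}
If a rule exists, the polynomial hierarchy collapses. In particular, $(D,\lambda)\mapsto m_\lambda(D)$ is not in $\SP$ unless the polynomial hierarchy collapses.
\end{theo}

\begin{proof}
By Stockmeyer's theorem \cite{St}, the number of words $z$ accepted by $\mathcal R$ can be estimated within a factor $2$ in polynomial time with an oracle in $(\Sigma_2^{\mathsf p})^{\mathcal R}\subseteq\PH$. Such an estimate separates the two cases of Proposition \ref{gap}. Hence the language $\{(A,c)\mid\per A=c\}$ belongs to some level $\Sigma_t^{\mathsf p}$.

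We conclude by a standard argument, as in \cite{CP}. The $0/1$ permanent is $\SP$-complete \cite{V2}. Guessing and then verifying the answers of a permanent oracle shows that $\mathsf P^{\SP}\subseteq\Sigma_{t+1}^{\mathsf p}$. Since $\PH\subseteq\mathsf P^{\SP}$ by Toda's theorem \cite{T}, we get $\PH=\Sigma_{t+1}^{\mathsf p}$.
\end{proof}

\section{Polynomial space}\label{s7}

This section determines the exact complexity of the multiplicities. We call \emph{polynomial space function} a map $\varphi:\{0,1\}^*\to\N$ which is computable in polynomial space and whose values have polynomially many digits.

\begin{lemma}\label{upper}
Both $m_\lambda(D)$ and $\dim S^D$ are polynomial space functions.
\end{lemma}

\begin{proof}
They are at most $n!$. They are the ranks of the coefficient matrix of $F_{D,\lambda}$ and of the matrix of right multiplication by $c_Dr_D$ on $\Q[\Sn]$. These integer matrices have size $2^{n^{O(1)}}$, and each entry can be computed in polynomial space by running through permutations. The rank of an integer matrix written with $s$ bits is computable in uniform $\mathsf{NC}^2$ (see \cite{ABO}), hence in space $O(\log^2s)$ \cite{B}. We run this algorithm, recomputing the entries whenever they are needed.
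\end{proof}

For the converse we encode the steps of a machine by binomials, as is classical for polynomial ideals \cite{May}.

\begin{theo}\label{pspace}
Let $\varphi$ be a polynomial space function. From a word $w$, one can construct in polynomial time a diagram $D$, a thick hook $\Gamma$ and an integer $N$ such that
$$m_\Gamma(D)=N+\varphi(w).$$
In particular, computing $m_\lambda(D)$ is $\PSPACE$-complete.
\end{theo}

\begin{proof}
\textit{First step: a machine.} Choose $r$, polynomial in the length of $w$, with $\varphi(w)\leq2^r$. Take a deterministic one-tape machine which, on input $(w,z)$ with $z\in\{0,1\}^r$, accepts if and only if the integer written $z$ is less than $\varphi(w)$. We may assume that it halts with $z$ written in its original place, and that it uses at most $s$ squares and fewer than $2^T$ steps, with $s$ and $T$ polynomially bounded. We extend its transitions so that a next step is always defined: a halted machine stays as it is, and the head stays in place rather than leave the $s$ squares.

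A configuration $\kappa$ assigns a value to each of the following \emph{sites}: a control site, holding the state and the head position; the $s$ squares; and the $T$ bits of a clock. All assignments are allowed. We call $\kappa$ final if its clock shows $2^T-1$. Otherwise, $\kappa^+$ is obtained by performing one step and adding $1$ to the clock. Let $\kappa_z$ be the initial configuration on $(w,z)$, with clock $0$.

Take a variable $x_{\sigma,v}$ for each site $\sigma$ and each of its possible values $v$. For an assignment $\rho$ of some of the sites, put $x^\rho=\prod_\sigma x_{\sigma,\rho(\sigma)}$. Let $V$ be the span of three families:
\begin{enumerate}
\item $x^\kappa-x^{\kappa^+}$, for $\kappa$ not final;
\item $x^\kappa$, for $\kappa$ final and not accepting;
\item $x^{\kappa_z}$, for $z\in\{0,1\}^r$.
\end{enumerate}
By triangularity with respect to the clock, the first two families and the monomials of the final accepting configurations form a basis of the span of all the $x^\kappa$. The number $N$ of elements in the first two families is computable in polynomial time. Modulo these elements, $x^{\kappa_z}$ is zero if $z$ is rejected, and is the monomial of a final accepting configuration otherwise. This configuration determines $z$. Hence $\dim V=N+\varphi(w)$.\\

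\textit{Second step: a formula.} Each of the three families is a union of polynomially many sets of the form
\begin{equation}\label{box}
\Big\{\,U\cdot\prod_{\sigma\in\Omega}x_{\sigma,v_\sigma}\ \Big|\ v_\sigma\in X_\sigma\Big\},
\end{equation}
where $U$ is a monomial or a difference of two monomials, $\Omega$ is a set of sites and $X_\sigma$ a set of values.

For the first family, take $U=x^\rho-x^{\rho^+}$. Here $\rho$ assigns the control site, the scanned square, and the bits of the clock up to and including its lowest zero; $\rho^+$ gives the new values of the same sites. The other sites are free. For the second family, fix the control site and the clock. For the third, fix everything but the squares holding $z$, which range over $\{0,1\}$.

With the set (\ref{box}) we associate the formula
$$y_0\cdot U\cdot\prod_{\sigma\in\Omega}\Big(\sum_{v\in X_\sigma}y_{\sigma,v}\,x_{\sigma,v}\Big),$$
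using new variables $y$ for each set. Let $P$ be the sum of these formulas. The coefficients in $P$ of the monomials in $y$ are exactly the elements of the three families. So $\rk P=\dim V$, and Theorem \ref{univ} applies.
\end{proof}

\begin{cor}
The function $m_\lambda(D)$ is in $\GapP$ if and only if every polynomial space function is. In that case $\mathsf{PP}=\PSPACE$.
\end{cor}

\begin{proof}
The equivalence follows from Lemma \ref{upper} and Theorem \ref{pspace}. A language whose indicator function is in $\GapP$ belongs to $\mathsf{PP}$.
\end{proof}

\textbf{Remark.} The term $N$ cannot be removed unless $\mathsf{RP}=\PSPACE$. Indeed, $m_\lambda(D)\neq0$ can be tested by evaluating $F_{D,\lambda}$ at a random point.

\section{Dimensions}\label{s8}

We finally recover the multiplicity of a thick hook from dimensions alone. For $D\subseteq[I]\times[J]$, $\ell\geq1$ and $N\geq J$, let
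$$D^{\ell,N}=([\ell]\times[N])\cup\{(i+\ell,j)\mid(i,j)\in D\}.$$
The effect of adding full rows is a standard fact, which we deduce from Proposition \ref{howe}.

\begin{lemma}\label{rows}
The module $S^{D^{\ell,N}}$ is the direct sum of the $S^{(N^\ell,\lambda)}$, with multiplicities $m_\lambda(D)$.
\end{lemma}

\begin{proof}
Let $\mu$ occur in $S^{D^{\ell,N}}$. Then $\mu\subseteq[I+\ell]\times[N]$, so we may take $g$ and $h$ generic of sizes $I+\ell$ and $N$. Consider the matrix defining $F_{D^{\ell,N},\mu}$. For $i\leq\ell$, a nontrivial combination of its rows $(i,j)$, $j\in[N]$, has entries $g_{ia}\delta_{b,N}$. These $\ell$ combinations must be independent, so column $N$ of $\mu$ has at least $\ell$ cells. Thus $\mu$ has the form $(N^\ell,\lambda)$.

For any $\mu\subseteq[I+\ell]\times[N]$ of this form, let $g'$ be the upper left $\ell\times\ell$ block of $g$, and $g''$ its Schur complement. Adding multiples of the first $\ell$ rows of $g$ to the other rows amounts to row operations on our matrix. We can in this way make $g_{ia}=0$ for $a\leq\ell<i$, and then
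$$F_{D^{\ell,N},\mu}(g,h)=\pm(\det g')^N(\det h)^\ell\,F_{D,\lambda}(g'',h).$$
Lemma \ref{rank} and Proposition \ref{howe} conclude the proof.
\end{proof}

\begin{theo}\label{dim}
Computing $\dim S^D$ is $\PSPACE$-complete under polynomial time Turing reductions.
\end{theo}

\begin{proof}
The upper bound is Lemma \ref{upper}. Let $D\subseteq[I]\times[J]$ and $\Gamma=(J^k,2^{I-k})$ both have $n$ cells. By Theorem \ref{pspace}, it suffices to compute $m_\Gamma(D)$ in polynomial time from dimensions of Specht modules.

Put $\ell=k+J$. The hook length formula gives
$$f^{(N^\ell,\lambda)}=\binom{n+\ell N}{n}f^{(N^\ell)}f^\lambda\prod_{(a,b)\in\lambda}\frac{N+a-b}{N+\ell+a-b}.$$
By Lemma \ref{rows}, the dimension of $S^{D^{\ell,N}}$ therefore yields the value at $z=N$ of the rational function
$$\Phi(z)=\sum_{\lambda\subseteq[I]\times[J]}m_\lambda(D)f^\lambda\prod_{(a,b)\in\lambda}\frac{z+a-b}{z+\ell+a-b},$$
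the sum being over partitions of $n$. The product of $\Phi$ with $\prod_{(a,b)\in[I]\times[J]}(z+\ell+a-b)$ is a polynomial of degree at most $IJ$. So $\Phi$ is found by interpolation from the values $N=J,\dots,J+IJ$.

No denominator vanishes at $z=2-k$. The product indexed by $\lambda$ vanishes there to an order equal to the number of cells of $\lambda$ on the diagonal $a-b=k-2$. For $\Gamma$ there are two such cells, $(k-1,1)$ and $(k,2)$. Any other $\lambda$ in the sum has a cell outside $\Gamma$. It then contains $(k+1,3)$, and the order is at least three. Hence the value of $\Phi(z)/(z+k-2)^2$ at $z=2-k$ is $m_\Gamma(D)$ times a nonzero rational number, which is computable in polynomial time from $k$, $I$ and $J$.
\end{proof}

In particular, unless $\mathsf P^{\SP}=\PSPACE$, no family of fillings recognizable in polynomial time indexes a basis of $S^D$ for all diagrams $D$, even in characteristic zero.

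\end{document}
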